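\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\uK}{u_{\mathrm{KPP}}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Monostable pulled fronts from arbitrary initial data in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider monostable reaction-diffusion equations in $\R^N$ whose minimal front speed is linearly determined, without the KPP condition. We prove that, up to a multiplicative constant, they have only two possible behaviors. If the minimal front has slow decay, every solution is comparable to the Fisher-KPP solution with the same initial datum. If it has fast decay, every solution is comparable to the solution of the linearized equation, truncated at $1$. The constant is uniform in time, in space and over all initial data. This locates the level sets up to a bounded time error in any geometry. It also shows that the speed is linearly determined exactly when all solutions are bounded by a multiple of their linearization, and that a superposition principle holds, up to a constant factor, exactly in the fast decay case.
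\end{abstract}

\section{Introduction}

We study the equation
\begin{equation}\label{eq:main}
\partial_t u=\Delta u+f(u),\quad t>0,\ x\in\R^N,
\end{equation}
in any dimension $N\geq1$. The reaction $f\in C^{1,\alpha}([0,1])$, with $0<\alpha\leq1$, is monostable:
\begin{equation}\label{eq:mono}
f(0)=f(1)=0,\quad f'(0)=1,\quad f'(1)<0,\quad f>0\ \mbox{ in }(0,1).
\end{equation}
The value of $f'(0)$ is only a normalization. The initial datum is any measurable function such that
\begin{equation}\label{eq:ini}
0\leq u_0\leq1 .
\end{equation}

Planar traveling waves exist for all speeds $c\geq c^*$, where $c^*\geq2$, and solutions with nontrivial compactly supported data spread with speed $c^*$~\cite{AW}. The minimal front is called \textit{pulled} if $c^*=2$ and \textit{pushed} otherwise. In the pulled case the speed is also said to be linearly determined, because $2$ is the speed of the solution of the linearized equation,
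\begin{equation}\label{eq:w}
w(t,x):=e^t\,(G_t*u_0)(x),\qquad G_t(x):=(4\pi t)^{-N/2}e^{-|x|^2/4t}.
\end{equation}
Under the KPP condition $f(u)\leq u$ this has an obvious explanation, namely $u\leq w$. But many pulled fronts are not of the KPP type. For instance
\begin{equation}\label{eq:example}
f_a(u)=u(1-u)(1+au),\quad a\geq0,
\end{equation}
is KPP only for $a\leq1$, and is pulled for all $a\leq2$~\cite{HR}. For such reactions, the equality $c^*=2$ is a statement about an ODE. The question is how much it says about the Cauchy problem.

In the KPP case the position of the front is well understood. It is $2t-\frac32\ln t+O(1)$ for steep data on the line~\cite{Bramson,HNRR}, and $2t-\frac{N+2}{2}\ln t+O(1)$ for compactly supported data in $\R^N$~\cite{Ducrot,Gartner,RRR}. Other drifts arise from other tails~\cite{AGX,Bramson} and from unbounded initial supports~\cite{HamelRossi}. Moreover, Zlato\v{s} showed that, to leading order, KPP dynamics depend on $f$ only through $f'(0)$ and obey a superposition principle~\cite{Zlatos2}.

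Without the KPP condition, Giletti~\cite{Giletti} found that the drift depends on the tail of the minimal front. For $N=1$, $f\in C^2$ and front-like data vanishing on a half-line, the position is $2t-\frac32\ln t+O(1)$ if this tail is of order $ze^{-z}$ (see also~\cite{AveryScheel}), and $2t-\frac12\ln t+o(\ln t)$ if it is of order $e^{-z}$. The latter error was conjectured there to be $O(1)$. An, Henderson and Ryzhik, who call these fronts \textit{pushmi-pullyu}~\cite{AHR1}, obtained the position up to $o(1)$ on the line, for a class of reactions satisfying a convexity condition and for such data which are also steeper than the front~\cite{AHR2}. General tails were treated for a one-dimensional free boundary model in~\cite{BBD,BPT}. In higher dimensions, Kiyono~\cite{Kiyono} studied data whose tail is that of a planar front with a bounded shift. At the minimal speed this requires the tail $ze^{-z}$ and $f'\leq f'(0)$ near $0$.

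The purpose of this paper is to treat all pulled reactions, all initial data and all dimensions at once. Since there is no single moving frame in this generality, we compare the solutions themselves.

\section{Main results}

Assume that $c^*=2$, and let $U_*$ be the minimal front:
$$U_*''+2U_*'+f(U_*)=0,\qquad U_*'<0,\qquad U_*(-\infty)=1,\quad U_*(+\infty)=0 .$$
Fix $\delta\in(0,\alpha)$. By standard ODE theory~\cite{CL}, as $z\to+\infty$,
\begin{equation}\label{eq:asymp}
e^zU_*(z)=Bz+A+O(e^{-\delta z}),
\end{equation}
and this expansion may be differentiated twice. Following~\cite{Giletti}, we speak of \textit{slow decay} if $B>0$, and of \textit{fast decay} if $B=0$, in which case $A>0$. In~\eqref{eq:example}, the decay is slow for $a<2$ and fast for $a=2$.

We denote by $\uK$ the solution of $\partial_tu=\Delta u+u(1-u)$ with the same initial datum $u_0$.

\begin{theo}\label{th:main}
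Assume~\eqref{eq:mono} and $c^*=2$. There exists $C>0$, depending only on $f$ and $N$, such that the following holds for every $u_0$ satisfying~\eqref{eq:ini}, all $t>0$ and all $x\in\R^N$.
\begin{itemize}
\item[$(i)$] If $B>0$, then
$$C^{-1}\,\uK(t,x)\leq u(t,x)\leq C\,\uK(t,x).$$
\item[$(ii)$] If $B=0$, then
$$C^{-1}\min\{1,w(t,x)\}\leq u(t,x)\leq C\min\{1,w(t,x)\}.$$
\end{itemize}
\end{theo}

A first consequence is the location of the level sets.

\begin{cor}\label{cor:level}
Under the same assumptions, let $u_0$ be nontrivial. Let $T(x)$ be the first time $t\geq1$ at which $\uK(t,x)\geq\frac12$ if $B>0$, or at which $w(t,x)\geq1$ if $B=0$. For any $\lambda\in(0,1)$ there is $X>0$, depending only on $\lambda$, $f$ and $N$, such that
$$u(t,x)<\lambda\ \mbox{ if }\ 1\leq t\leq T(x)-X,\qquad u(t,x)>\lambda\ \mbox{ if }\ t\geq T(x)+X .$$
\end{cor}

Thus every result locating Fisher-KPP fronts up to a bounded time error extends to all reactions with slow decay. This includes the position $2t-\frac{N+2}{2}\ln t+O(1)$ for compactly supported data. In the fast decay case it only remains to evaluate the integral~\eqref{eq:w}. This gives for example the following positions, up to $O(1)$:
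\begin{itemize}
\item $|x|=2t-\frac N2\ln t$ for compactly supported data;
\item $x=2t-\frac12\ln t$ in the setting of~\cite{Giletti}, as conjectured there;
\item $x=2t+\frac k2\ln t$ if $N=1$ and $u_0$ is front-like with a tail comparable to $x^ke^{-x}$, $k>-1$;
\item $x_N=2t-\frac{1+k}{2}\ln t$ along the axis $x'=0$, if $u_0$ is the indicator function of the set $\{x_N\leq-k\ln(1+|x'|)\}$ and $0\leq k<N-1$.
\end{itemize}

A second consequence is that linear determinacy and fast decay can be characterized in terms of the Cauchy problem.

\begin{theo}\label{th:char}
Assume only~\eqref{eq:mono}.
\begin{itemize}
\item[$(i)$] We have $c^*=2$ if and only if there is $C>0$ such that $u\leq Cw$ for all data~\eqref{eq:ini}.
\item[$(ii)$] We have $c^*=2$ and $B=0$ if and only if there is $C>0$ with the following property. Whenever a datum~\eqref{eq:ini} is a finite sum of data $u_0^i\geq0$, the corresponding solutions satisfy
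$$C^{-1}\min\Big\{1,\sum_iu^i\Big\}\leq u\leq C\min\Big\{1,\sum_iu^i\Big\}.$$
\end{itemize}
\end{theo}

We do not address the position of pushed fronts, nor corrections smaller than $O(1)$.

Let us explain the difficulty. Seen from the leading edge, a front with slow decay acts as a Dirichlet boundary, and a front with fast decay as a Neumann boundary~\cite{AHR2,Giletti}. For general data this boundary has no prescribed shape, and fronts with different speeds and directions may collide at arbitrarily large times. Since the Neumann condition is critical, small errors made at the front may accumulate. Our main idea is that the operator $(2-\partial_t)^{-1}$ turns the Neumann problem into a Dirichlet problem, with a remainder whose sign is given by an inequality of the Li-Yau type. On the line, a transformation in the space variable plays a similar role for the free boundary model of~\cite{BBD,BPT}. Working in the time variable is what removes the need for a direction of propagation.

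\paragraph{Plan of the paper.} Section~\ref{sec:simple} introduces a change of unknown and illustrates it on an explicit example. Section~\ref{sec:general} contains the comparison arguments in the general case. They are put together in Section~\ref{sec:conclusion}. An estimate on bounded subsolutions of the linear equation is proved in the Appendix.

Unless otherwise stated, the positive constants $C$ and $c$ depend only on $f$ and $N$. We write $X\asymp Y$ if $cY\leq X\leq CY$, and $\theta_\pm=\max\{\pm\theta,0\}$. The notation $o(1)$ and the words ``$t$ large'' are uniform with respect to the other variables and to $u_0$.

\section{A short argument in a special case}\label{sec:simple}

For a function $\varphi(t,x)$, set
$$\cN[\varphi]:=\partial_t\varphi-\Delta\varphi+|\nabla\varphi|^2+1,\qquad b[\varphi]:=1-|\nabla\varphi|^2 .$$
The function $\ell:=-\ln w$ solves $\cN[\ell]=0$. On the other hand, if $\tilde u=U_*(\varphi)$, then
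\begin{equation}\label{eq:phi}
\partial_t\tilde u-\Delta\tilde u-f(\tilde u)=U_*'(\varphi)\big(\cN[\varphi]+m(\varphi)\,b[\varphi]\big),\qquad m:=1+\frac{U_*''}{U_*'} .
\end{equation}
The reaction now enters only through the function $m$, multiplied by $b[\varphi]$. This last factor measures how much flatter than $U_*$ the solution is; it is a variant of the shape defect function of~\cite{AHR2}. From the equation for $U_*$ we have
\begin{equation}\label{eq:m1}
m=\frac{f(U_*)}{|U_*'|}-1>-1,\qquad f'(U_*)=1-m^2-m',\qquad m(-\infty)=\sqrt{1-f'(1)}>1 .
\end{equation}
By~\eqref{eq:asymp}, as $\theta\to+\infty$,
\begin{equation}\label{eq:m2}
m(\theta)=\frac1\theta+O(\theta^{-2})\ \mbox{ if }B>0,\qquad |m(\theta)|+|m'(\theta)|=O(e^{-\delta\theta})\ \mbox{ if }B=0 .
\end{equation}

Take for instance $a=2$ in~\eqref{eq:example}, so that $U_*(z)=(1+e^z)^{-1}$ and $m=2U_*>0$. Suppose also that $u_0>0$ and $|\nabla u_0|\leq u_0$. Then $|\nabla w|\leq w$, that is $b[\ell]\geq0$. By~\eqref{eq:phi}, $U_*(\ell)$ is a subsolution, and therefore
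$$u\geq\frac{w}{1+w}.$$
This is the lower bound in Theorem~\ref{th:main}~$(ii)$. Such compositions of a front with a linear solution were used for KPP equations in~\cite{Zlatos1}.

The same computation suggests that, as long as $b\geq0$, a larger $m$ gives a larger solution. Three things are missing in general. The inequality $b\geq0$ holds only up to an error which is not integrable in time. The function $m$ may change sign. Finally, a positive $m$ works against the upper bound $u\leq Cw$.

\section{The general pulled case: sub and supersolutions}\label{sec:general}

In this section $c^*=2$, and $u_0$ is smooth, periodic in each variable, and takes its values in $(0,1)$. No constant will depend on the period. Periodicity only ensures that first contact points exist. We let $h:=G_t*u_0=e^{-t}w$. If $L$ is a Lipschitz constant of $f$, then
\begin{equation}\label{eq:short}
h\leq u\leq e^{Lt}h .
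\end{equation}
For a function $\chi$ of the variable $p\in\R^N$, we define
$$w[\chi](t,x):=e^t\int_{\R^N}G_t(x-y)\,\chi\Big(\frac{x-y}{2t}\Big)u_0(y)\,dy .$$
Since $u_0\leq1$, we have $w[e^{(t-1)(|p|^2-1)}]\leq e\,t^{N/2}$. By Jensen's inequality, for $t\geq2$,
\begin{equation}\label{eq:moment}
w\big[(|p|^2-1)_+\big]\leq C\,\frac{\ln t+\ell_+}{t}\,w .
\end{equation}

\subsection{A correction lemma}

All the errors below will be bounded by a multiple of
$$\cE(t,\theta):=\frac{\omega(\theta)\ln t}{t}+\frac{1}{t(1+\theta_+)}+t^{-5/4},\qquad\omega(\theta):=(1+\theta_+)^{-5/4}.$$
They are absorbed by a small time-dependent change of the unknown.

\begin{lem}\label{lem:corr}
Let $\sigma\in\{-1,1\}$, and let $m\in C^1(\R)$ be any function such that $m(-\infty)\in(1,+\infty)$ and $m=\iota/\theta+O(\theta^{-2})$ at $+\infty$, with $\iota\in\{0,1\}$. There are $R,C>0$ such that, for any $K\geq1$, there is a function $\rho(t,\theta)$ with the following property for $t$ large (depending on $K$). For any $C^{1,2}$ function $\varphi$, the function $\hat\varphi:=\varphi+\sigma\rho(t,\varphi)$ satisfies
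\begin{equation}\label{eq:corr}
\cN[\hat\varphi]+\hat m\,b[\hat\varphi]=J\,\big(\cN[\varphi]+m(\varphi)b[\varphi]\big)+\sigma g .
\end{equation}
Here $J=1+\sigma\partial_\theta\rho$, $\hat m$ and $g$ are functions of $(t,\theta)$, evaluated at $\theta=\varphi$, and:
\begin{itemize}
\item[$(a)$] $-Ct^{-3/4}\leq\partial_\theta\rho\leq0$, \ $\partial_t\rho\leq1/t$, \ and \ $\sup_{\theta\geq0}|\rho|=o(1)$;
\item[$(b)$] $|\hat m-m|\leq Ct^{-3/4}\one_{\theta\leq2\sqrt t}$, \ and \ $\sigma(\hat m-m)\leq0$ for $\theta\geq R$;
\item[$(c)$] $g\geq K\cE$ for $\theta\geq-2m(-\infty)t$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mu(\theta):=\exp(2\int_0^\theta m)$ and $S:=\mu^{-1}\int_{-\infty}^\theta\mu\omega$, so that $S'+2mS=\omega$. Then $S(-\infty)=1/(2m(-\infty))$, and $S\asymp\theta^{-\iota/4}$ at $+\infty$. In particular $S$ and $S'$ are bounded, and $S'/S\to0$ at $+\infty$. Take a smooth nonincreasing $\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$. With $K'$ to be chosen, set
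$$s(t,\theta):=t^{-3/4}S(\theta)\,\zeta(\theta/\sqrt t),\qquad\rho(t,\theta):=-K't^{-1/4}+\int_\theta^{+\infty}s(t,z)\,dz .$$
We have $|\partial_ts|\leq Ct^{-7/4}$, and $\partial_ts\leq0$ for $\theta\leq0$. Property $(a)$ follows.

Write $k=1-m$ and $s'=\partial_\theta s$. Then $J=1-\sigma s$, $\nabla\hat\varphi=J\nabla\varphi$, and
$$\partial_t\hat\varphi-\Delta\hat\varphi=\sigma\partial_t\rho+J(\partial_t\varphi-\Delta\varphi)+\sigma s'|\nabla\varphi|^2 .$$
Substituting $|\nabla\varphi|^2=(1-b[\hat\varphi])/J^2$, we obtain~\eqref{eq:corr} with
$$\hat m=m-\sigma\Big(\frac{ks}{J}-\frac{s'}{J^2}\Big),\qquad
g=\partial_t\rho+2s-ks\Big(1+\frac1J\Big)+\frac{s'}{J^2}.$$
For large $\theta$ we have $k\geq\frac12$ and $s'\leq sS'/S\leq s/4$. This gives $(b)$.

Next, $g=\partial_t\rho+s'+2ms+O(t^{-3/2})$. For all $\theta$,
$$s'+2ms\geq t^{-3/4}\omega-Ct^{-5/4},\qquad
\partial_t\rho\geq\Big(\frac{K'}4-C\Big)t^{-5/4}-\frac34t^{-7/4}\int_{-\theta_-}^0S .$$
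The last integral vanishes if $\theta\geq0$. If $-2m(-\infty)t\leq\theta\leq0$, it is at most $(1+o(1))t$, while $\omega=1$. Hence $g\geq\frac15t^{-3/4}\omega+2Kt^{-5/4}$ in the range of $(c)$, if $K'$ is large. Since $\frac{1}{t(1+\theta_+)}\leq t^{-7/8}\omega+t^{-3/2}$, this implies $(c)$.
\end{proof}

\subsection{Both cases: a supersolution from a model equation}\label{sec:model}

We first bound $u$ by the solution of a model equation, for which sharp differential inequalities are available. Fix $0<\gamma<\min\{\delta,4/N\}$ and $M:=4+\sup m$, and define $m_0$ by
$$\frac1{m_0(\theta)}=\frac1M+\frac1\gamma\ln(1+e^{\gamma\theta})\ \mbox{ if }B>0,\qquad
\frac1{m_0(\theta)}=\frac1M+e^{\gamma\theta}\ \mbox{ if }B=0 .$$
In both cases $m_0(-\infty)=M>5$, and
\begin{equation}\label{eq:m0}
0<-m_0'\leq\gamma m_0\ \mbox{ on }\R,\qquad(\theta+1)|m_0'|\geq m_0\ \mbox{ for large }\theta .
\end{equation}
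Let $U_0$ be the function decreasing from $1$ to $0$ whose derivative is proportional to $\exp(-\theta+\int_0^\theta m_0)$. Then $U_0\asymp U_*$ on $\R$. Define $f_0$ by $f_0(U_0)=(1+m_0)|U_0'|$. Then~\eqref{eq:phi} holds for $(f_0,U_0,m_0)$, and $f_0'(U_0)=1-m_0^2-m_0'$. When $B>0$ this last expression equals $1-m_0^2/(1+e^{\gamma\theta})$. Therefore $f_0$ is a $C^1$ monostable reaction, and on $[0,1]$,
\begin{equation}\label{eq:f0}
|f_0(s)-s|\leq Cs^{1+\gamma},\qquad\mbox{and}\qquad f_0(s)\leq s-cs^{1+\alpha}\ \mbox{ if }B>0 .
\end{equation}
Given $t_0\geq2$ and $a\in(0,1)$, let $\overline u$ solve
$$\partial_t\overline u=\Delta\overline u+f_0(\overline u)\ \mbox{ for }t>t_0,\qquad\overline u(t_0,\cdot)=a\,h(t_0,\cdot).$$
Up to increasing $L$, we have $ah\leq\overline u\leq e^{Lt}h$. The function $\psi:=U_0^{-1}(\overline u)$ is smooth and solves
\begin{equation}\label{eq:psi}
\cN[\psi]+m_0(\psi)b[\psi]=0 .
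\end{equation}

\begin{prop}\label{prop:model}
With $t_0$ and $a$ as in Lemma~\ref{lem:LY} below, $u\leq C\overline u$ on $[t_0,+\infty)\times\R^N$.
\end{prop}

The following estimates are modeled on those of Hamilton~\cite{Hamilton} and of Li and Yau~\cite{LY}; see also~\cite{CLPW} for Fisher's equation. It is essential that their left-hand sides vanish on the minimal front.

\begin{lem}\label{lem:LY}
There are $t_0$ and $a$, depending only on $f$ and $N$, such that $\psi\geq-(1+M)t$ and, for $t\geq2t_0$,
\begin{equation}\label{eq:grad}
|\nabla\psi|^2-1\leq C\,\frac{1+\psi_+}{t},
\end{equation}
\begin{equation}\label{eq:LY}
\partial_t\psi+|\nabla\psi|^2+1\leq\frac Ct .
\end{equation}
\end{lem}

\begin{proof}
For small $a$ we have $\psi(t_0,\cdot)\geq0$, and $\partial_t\psi\geq-1-M$ at a spatial minimum. This gives the lower bound. Let $P=|\nabla\psi|^2$, $b=1-P$, $k=1-m_0$ and $\cL=\partial_t-\Delta+2k(\psi)\nabla\psi\cdot\nabla$. By~\eqref{eq:psi},
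$$\cL\psi=k(P-1)-2m_0,\qquad\cL\partial_t\psi=|m_0'|\,b\,\partial_t\psi,\qquad\cL P=-2|D^2\psi|^2+2|m_0'|\,bP .$$

We claim that $P-1<F(t,\psi)/t$, where $F(t,\theta):=K_0e^{-\theta/t}+F_1(\theta)$. Here $F_1$ is smooth and convex, vanishes for $\theta\leq-2$, and equals $2\theta+2$ for $\theta\geq0$. Together with the lower bound on $\psi$, this implies~\eqref{eq:grad}. At a first contact point we would have $\mathcal R\leq0$, where
$$\mathcal R:=\partial_tF-\frac Ft+F'\Big(\frac{kF}{t}-2m_0\Big)+\Big(1+\frac Ft\Big)\big(2|m_0'|F-F''\big)$$
and primes denote derivatives in $\theta$. Fix $R_0\geq2$ such that $k\geq\frac34$ and $(\theta+1)|m_0'|\geq m_0$ for $\theta\geq R_0$, and $m_0\geq M-1$ for $\theta\leq-R_0$.

On $[-R_0,R_0]$, $\mathcal R$ converges uniformly to $2|m_0'|(K_0+F_1)-F_1''-2m_0F_1'$ as $t\to+\infty$. We fix $K_0$ so that this limit is positive.

For $\theta\geq R_0$ and $t\geq4K_0$, we have $\partial_tF\geq0$ and $\frac74\leq F'\leq2$. Moreover $2|m_0'|F\geq2m_0F'$ and $(1+F/t)F''\leq2F/t^2$. Hence $\mathcal R\geq F/(4t)-2F/t^2$.

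For $-(1+M)t\leq\theta\leq-R_0$, we have $F=K_0e^{-\theta/t}$ and $k\leq-1$, so that
$$\mathcal R\geq\frac Ft\Big(\frac\theta t-1+2m_0-\frac1t\Big)\geq\frac Ft\Big(M-4-\frac1t\Big).$$

Thus $\mathcal R>0$ for $t\geq t_0$, if $t_0$ is large. It remains to check the claim at time $t_0$. Since $h\leq1$ solves the heat equation, Hamilton's estimate~\cite{Hamilton} gives $t|\nabla\ln h|^2\leq\ln(1/h)$. Therefore, at time $t_0$,
$$P\leq\Big(\frac{U_0}{U_0'}\Big)^2(\psi)\,\frac{\ln(1/U_0(\psi))}{t_0}\leq\frac{2\psi}{t_0},$$
provided that $a$ is small, so that $\psi$ is large. The claim is proved.

Now let $y:=\partial_t\psi+P+1=\Delta\psi-m_0b$. Then $\cL y=-2|D^2\psi|^2+|m_0'|b(y-b)$, and $N|D^2\psi|^2\geq y^2+2m_0by$. Recall that $|m_0'|\leq4m_0/N$. Wherever $y>0$, we get
$$\cL y\leq-\frac2Ny^2-\Big(\frac4Nm_0-|m_0'|\Big)by\leq-\frac2Ny^2+\frac4Nm_0b_-\,y\leq-\frac2Ny^2+\frac Cty,$$
by~\eqref{eq:grad}. The maximum principle gives $y\leq C'/(t-t_0)$, hence~\eqref{eq:LY}.
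\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
As in~\cite{FM}, we first use the stability of the state $1$. Let $\tilde u:=(1-t^{-2})u$ and $\varphi:=U_*^{-1}(\tilde u)$, so that $\varphi\geq-C\ln t$. We have
$$\partial_t\tilde u-\Delta\tilde u-f(\tilde u)=2t^{-3}u+(1-t^{-2})f(u)-f(\tilde u)\leq Ct^{-2}u .$$
For $t$ large the left-hand side is nonpositive where $\tilde u$ is close to $1$, because $f'(1)<0$. Elsewhere $u\leq C|U_*'(\varphi)|$. By~\eqref{eq:phi}, $\cN[\varphi]+m(\varphi)b[\varphi]\geq-Ct^{-2}$. Let $\hat\varphi$ be given by Lemma~\ref{lem:corr} with $\sigma=1$. By $(a)$, $|\hat\varphi-\varphi|\leq1$ for $t$ large.

By~\eqref{eq:m2} and the definition of $m_0$, we have $m_0(\theta+1-\Lambda)\geq m(\theta)$ on a fixed right half-line for all large $\Lambda$. On any left half-line, $m_0(\theta+1-\Lambda)\to M$ uniformly as $\Lambda\to+\infty$. So we can fix $\Lambda$ such that
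\begin{equation}\label{eq:order}
m_0(\theta+1-\Lambda)\geq m(\theta)+\one_{\theta\leq R}\quad\mbox{for all }\theta\in\R .
\end{equation}

We will choose $K$, then a large time $t_1$, then $\tau>0$, so that
\begin{equation}\label{eq:claim}
\hat\varphi(t,x)>\psi(t+\tau,x)+\Lambda\quad\mbox{for }t\geq t_1 .
\end{equation}
Given $t_1$, the bounds $\overline u\geq ah$ and~\eqref{eq:short} show that $\psi(t_1,\cdot)\leq\varphi(t_1,\cdot)+C(t_1)$. Moreover $\partial_t\psi\leq-\frac12$ by~\eqref{eq:LY}. So~\eqref{eq:claim} holds at time $t_1$ if $\tau$ is large.

At a first contact point, the two sides of~\eqref{eq:claim} have the same gradient, hence the same $b$, and $\cN[\hat\varphi]\leq\cN[\psi]$. With $\theta=\varphi(t,x)$, this gives
\begin{equation}\label{eq:contact}
K\cE(t,\theta)+(m_0(\psi)-\hat m)\,b\leq Ct^{-2},\qquad|\psi-\theta+\Lambda|\leq1 .
\end{equation}
By~\eqref{eq:order}, \eqref{eq:m2} and $(b)$,
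$$0\leq m_0(\psi)-\hat m\leq C(1+\theta_+)^{-2}+Ct^{-3/4}\one_{\theta\leq2\sqrt t}.$$
Also $b\geq-C(1+\theta_+)/t$ by~\eqref{eq:grad}. Thus $(m_0(\psi)-\hat m)b\geq-C\cE$, where $C$ does not depend on $K$, $t_1$ or $\tau$. This contradicts~\eqref{eq:contact} if $K$ is large. So~\eqref{eq:claim} holds, and $u(t,x)\leq C\overline u(t+\tau,x)$ for $t\geq t_1$.

It remains to remove the shift $\tau$. Suppose first that $h(t,x)\geq e^{-(L+1)t}$. Then $\psi(t,x)\leq Ct$, and by~\eqref{eq:grad}, $\nabla\psi(t,\cdot)$ is bounded on the set where $\psi\leq Ct$. Hence $\overline u(t,x+\xi)\leq e^{C|\xi|}\overline u(t,x)$ for all $\xi$, and
$$\overline u(t+\tau,x)\leq e^{L\tau}\,\big(G_\tau*\overline u(t,\cdot)\big)(x)\leq C\overline u(t,x).$$
On the set where $h<e^{-(L+1)t}$, both $u$ and $\overline u$ are less than $e^{-t}$. There, by~\eqref{eq:f0}, the ratio $r=u/\overline u$ satisfies
$$\partial_tr-\Delta r-2\nabla\ln\overline u\cdot\nabla r\leq Ce^{-\gamma t}r .$$
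Since $r$ is bounded for $t_0\leq t\leq t_1$, the maximum principle shows that it is bounded for all times.
\end{proof}

\subsection{The fast decay case: the upper bound}

\begin{prop}\label{prop:upper}
If $B=0$, then $u\leq Cw$.
\end{prop}

Define
$$H(\theta):=\int_\theta^{+\infty}\exp\Big(-z-4\int_z^{+\infty}m_0\Big)dz,\qquad I:=\frac{H+H'}{2}.$$
Then $H\asymp\min\{1,e^{-\theta}\}$ and $H''=(4m_0-1)H'$. Also $I'=2m_0H'<0$, so that $0\leq I\leq H$. Let $\hat\psi=\psi+\rho(t,\psi)$ be given by Lemma~\ref{lem:corr}, now applied to $m_0$, with $\sigma=1$. The next lemma is the key step.

\begin{lem}\label{lem:key}
For suitable $K$ and $t_1$, and all $t\geq t_1$, we have $H(\hat\psi)\asymp\overline u$, $\partial_tH(\hat\psi)\geq0$ and
\begin{equation}\label{eq:key}
(\partial_t-\Delta-1)H(\hat\psi)\leq(\partial_t-2)I(\hat\psi).
\end{equation}
\end{lem}

\begin{proof}
The first two properties follow from $(a)$ and~\eqref{eq:LY}. A direct computation gives
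$$(\partial_t-\Delta-1)H(\hat\psi)-(\partial_t-2)I(\hat\psi)=H'(\hat\psi)\Big[\cN[\hat\psi]-2m_0(\hat\psi)\big(\partial_t\hat\psi+2|\nabla\hat\psi|^2\big)\Big].$$
We must show that the bracket is nonnegative. Let $b=b[\hat\psi]=1-J^2|\nabla\psi|^2$. By~\eqref{eq:LY}, $(a)$ and the inequality $J+1/J\geq2$,
$$\partial_t\hat\psi+2|\nabla\hat\psi|^2\leq\frac Ct-J+\Big(2-\frac1J\Big)(1-b)\leq\frac Ct-\Big(2-\frac1J\Big)b .$$
Since $\psi\geq-2Mt$, property $(c)$ applies. The bracket is therefore at least
$$K\cE(t,\psi)-\frac Ctm_0(\hat\psi)+Db,\qquad D:=2\Big(2-\frac1J\Big)m_0(\hat\psi)-\hat m .$$
By $(a)$, we have $J=1+o(1)$ and $m_0(\hat\psi)=(1+o(1))m_0(\psi)$. So by $(b)$,
$$0\leq D\leq Cm_0(\psi)+Ct^{-3/4}\one_{\psi\leq2\sqrt t}.$$
Finally $J\leq1$, so $b\geq-C(1+\psi_+)/t$ by~\eqref{eq:grad}. The bracket is at least $(K-C)\cE$, and we take $K$ large.
\end{proof}

Integrating~\eqref{eq:key} in time produces a bounded subsolution of the linear equation.

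\begin{lem}\label{lem:rough}
For $t\geq t_0$, we have $u\leq C\big(w^{1/2}+e^{-\sqrt t/3}\big)$.
\end{lem}

\begin{proof}
By~\eqref{eq:short} and translation invariance, it is enough to consider a point $(T,0)$ with $T\geq2t_1$. For $t_1\leq t\leq T$, let
$$v(t,x):=\int_t^{T+1}e^{-2(s-t)}H(\hat\psi(s,x))\,ds .$$
Then $0\leq v\leq C$, and $u(T,0)\leq Cv(T,0)$ by Proposition~\ref{prop:model} and Lemma~\ref{lem:key}. By~\eqref{eq:key},
$$(\partial_t-\Delta-1)v\leq e^{-2(T+1-t)}(I-H)(\hat\psi(T+1,x))-I(\hat\psi(t,x))\leq0 .$$
Since $\partial_tv=2v-H(\hat\psi)$, this also gives $(1-\Delta)v\leq H(\hat\psi)$. At time $t_1$ the right-hand side is at most $Cw$. Hence $v\leq C(1-\Delta)^{-1}w$ at time $t_1$, and by comparison at all later times. With $\tau=T/2$, we get
$$v(T-\tau,x)\leq C\int_T^{+\infty}\!\!\int_{\R^N}e^{2T-r-\tau}\,G_{r-\tau}(x-y)\,u_0(y)\,dy\,dr .$$
We bound each Gaussian by a tangent exponential. With $p=y/2r$,
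$$G_{r-\tau}(x-y)\leq2^{N/2}G_r(y)\,e^{p\cdot x-|p|^2\tau}.$$
So Proposition~\ref{prop:app} applies to a multiple of $v(T+\cdot,\cdot)$. With the function $j$ defined there, it gives
$$v(T,0)^2\leq C\int_{\R^N}u_0(y)\int_T^{+\infty}j\Big(\frac y{2r}\Big)\vartheta_y(r)\,dr\,dy,\qquad\vartheta_y(r):=e^{2T-r}G_r(y).$$

We have $j\leq2$, and $\int_0^{+\infty}e^{-r}G_r(y)\,dr\leq Ce^{-|y|}$ for $|y|\geq1$. So the region $|y|>2T+\sqrt T$ contributes at most $CT^Ne^{-\sqrt T}$.

Now let $|y|\leq2T+\sqrt T$. The quantity $-\vartheta_y'/\vartheta_y=1-|p|^2+\frac N{2r}$ is at least $-C/\sqrt T$ for $r\geq T$, and at least $c/\sqrt T$ for $r\geq T+\sqrt T$. Hence $\int_T^{+\infty}\vartheta_y\leq C\sqrt T\,\vartheta_y(T)$. Moreover $j(p)\leq-\vartheta_y'/\vartheta_y+C/\sqrt T$. The inner integral is thus at most $C\vartheta_y(T)=Ce^TG_T(y)$, and this region contributes at most $Cw(T,0)$.
\end{proof}

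This already bounds the position of the front. To improve the exponent $\frac12$ ahead of it, we use one more supersolution.

\begin{lem}\label{lem:tail}
Let $\kappa\in(0,1)$. On the set $\{t\geq2,\ w\leq1\}$ there is a smooth periodic function $\Xi$ such that
$$1\leq\Xi\leq C,\qquad(\partial_t-\Delta-1)(\Xi w)\geq(cw^\kappa-Ct^{-2})\,w,$$
with constants depending only on $\kappa$ and $N$.
\end{lem}

\begin{proof}
Let $\cL=\partial_t-\Delta+2\nabla\ell\cdot\nabla$, so that $(\partial_t-\Delta-1)(\Xi w)=w\cL\Xi$. Set $b=b[\ell]$ and $Q=\frac N{2t}-\Delta\ell$. Then $\nabla\ell=w[p]/w$ and $Q+|\nabla\ell|^2=w[|p|^2]/w$. Hence $Q\geq0$, and $Q+|b|\leq C(1+\ell)$ by~\eqref{eq:moment}. From $\cN[\ell]=0$ we get
$$\cL b=2|D^2\ell|^2,\qquad\cL Q=2|D^2\ell|^2-\frac N{2t^2},\qquad\cL e^{-\eta\ell}=a_\eta(b)e^{-\eta\ell},$$
where $a_\eta(b):=\eta b-\eta^2(1-b)$. Since $a_\eta$ is affine and increasing,
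$$\cL\big(a_\eta(b)e^{-\eta\ell}\big)\geq e^{-\eta\ell}\big(a_\eta(b)^2-C(1+\ell)|D^2\ell|\big).$$
Define
$$\Xi:=K_2+K_1\frac Q{1+Q}+a_{2\kappa/3}(b)\,e^{-2\kappa\ell/3}+a_\kappa(b)\,e^{-\kappa\ell}.$$
The functions $a_{2\kappa/3}$ and $a_\kappa$ have different zeros, so the sum of their squares is bounded below by a positive constant. Using also the concavity of $Q/(1+Q)$, we find
\begin{align*}
\cL\Xi&\geq ce^{-\kappa\ell}+\frac{cK_1|D^2\ell|^2}{(1+\ell)^2}-C(1+\ell)e^{-2\kappa\ell/3}|D^2\ell|-\frac{K_1N}{t^2}\\
&\geq ce^{-\kappa\ell}-\frac C{K_1}(1+\ell)^4e^{-4\kappa\ell/3}-\frac{K_1N}{t^2}.
\end{align*}
We choose $K_1$ large, and then $K_2$ so that $\Xi\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By Lemma~\ref{lem:rough}, $f(u)/u\leq1+Cw^{\alpha/2}+Ct^{-2}$ for $t\geq t_0$. Take $\kappa=\alpha/4$ in Lemma~\ref{lem:tail}. If $w_0$ is small and $C'$ is large, then $e^{-C'/t}\,\Xi w$ is a supersolution of the linear operator $\partial_t-\Delta-f(u)/u$ on the set $\{t\geq t_0,\ w\leq w_0\}$. The inequality $u\leq Cw$ is clear where $w\geq w_0$, and it follows from~\eqref{eq:short} for $t\leq t_0$. The comparison principle concludes the proof.
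\end{proof}

\subsection{The fast decay case: a subsolution}

\begin{prop}\label{prop:lower}
If $B=0$, then $u\geq c\min\{1,w\}$.
\end{prop}

Since $m$ may change sign, the function $U_*(\ell)$ of Section~\ref{sec:simple} must be modified. We split $w$ according to the variable $p$, and treat each piece separately.

Let $d>0$ be small. Take a smooth partition of unity $\chi_0,\dots,\chi_{n+1}$ of $\R^N$ such that:
\begin{itemize}
\item $\chi_0$ is supported in $\{|p|\leq1-d\}$, and $\chi_{n+1}$ in $\{|p|\geq1+d\}$;
\item for $1\leq i\leq n$, the support of $\chi_i$ is nonempty, has diameter at most $d$, and lies in $\{1-2d\leq|p|\leq1+2d\}$.
\end{itemize}
Set $w_i:=w[\chi_i]$ and $\ell_i:=-\ln w_i$, as well as $p_i:=w[p\chi_i]/w_i$ and $b_i:=1-|p_i|^2$. In this subsection, any dependence of constants on $d$ is indicated by a subscript. We write $\varepsilon:=(\ln t+\ell_+)/t$.

The first lemma says that, for a piece which is not negligible, $b_i$ varies slowly compared with its own size.

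\begin{lem}\label{lem:cells}
At a point where $t\geq2$ and $w_i\geq c_dw$, we have
\begin{equation}\label{eq:cell1}
\cN[\ell_i]=O_d(t^{-2}),\qquad\nabla\ell_i=p_i+O_d(t^{-1}).
\end{equation}
If moreover $1\leq i\leq n$, then
\begin{equation}\label{eq:cell2}
b_i\geq-C_d\,\varepsilon,\qquad b_i^2+|\nabla b_i|+|\partial_tb_i-\Delta b_i|\leq Cd\,|b_i|+C_d\,\varepsilon .
\end{equation}
\end{lem}

\begin{proof}
Differentiating under the integral gives
$$(\partial_t-\Delta-1)w[\chi]=-\frac{w[\Delta\chi]}{4t^2},\qquad\nabla w[\chi]=-w[p\chi]+\frac{w[\nabla\chi]}{2t},$$
and~\eqref{eq:cell1} follows. Let now $1\leq i\leq n$. Write $\langle\,\cdot\,\rangle=w[\,\cdot\,\chi_i]/w_i$, and let $\Sigma$ be the covariance matrix of $p$ for this average. The same formulas give
$$\nabla p_i=-\Sigma+O_d(t^{-1}),\qquad(\partial_t-\Delta+2\nabla\ell_i\cdot\nabla)p_i=O_d(t^{-2}).$$
Therefore
$$\nabla b_i=2\Sigma p_i+O_d(t^{-1}),\qquad(\partial_t-\Delta+2\nabla\ell_i\cdot\nabla)b_i=2|\Sigma|^2+O_d(t^{-1}).$$
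Consider $\beta(p):=1-|p|^2+|p-p_i|^2=1+|p_i|^2-2p\cdot p_i$. We have $\langle\beta\rangle=b_i$ and $2\Sigma p_i=-\langle(p-p_i)\beta\rangle$. By~\eqref{eq:moment},
$$\langle|\beta|\rangle\leq\big\langle\big|1-|p|^2\big|\big\rangle+\operatorname{tr}\Sigma\leq b_i+C_d\,\varepsilon .$$
Since $|p-p_i|\leq d$ on the support of $\chi_i$, we get $|\Sigma p_i|+|\Sigma|^2\leq Cd\,(b_i+C_d\varepsilon)$. Also $|b_i|\leq Cd$ at every point. This proves~\eqref{eq:cell2}.
\end{proof}

We next construct two profiles. The first one is for the pieces with $|p|$ close to $1$, and the second one for $w_0$.

\begin{lem}\label{lem:profiles}
There are a continuous function $q\asymp\min\{1,e^{-\delta\theta}\}$ and a function $\Gamma\in C^2(\R)$, both independent of $d$, such that
\begin{equation}\label{eq:Gamma}
|\Gamma|+|\Gamma'|+|\Gamma''|\leq Cq,\qquad1-2\Gamma'\geq c,\qquad m(1-2\Gamma')-\Gamma''=q/2 .
\end{equation}
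There is also a $C^1$ function $Y:\R\to(0,1]$, with $1-Y$ integrable, such that
\begin{equation}\label{eq:Y}
(1-Y)(1-YP)-YY'P+m(1-Y^2P)\geq c_d\,q\quad\mbox{for all }P\in[0,1-d].
\end{equation}
\end{lem}

\begin{proof}
The function $\mu=\exp(2\int_0^\theta m)$ tends to $0$ at $-\infty$. Because $B=0$, it has a finite positive limit at $+\infty$. So we can choose $q\asymp\min\{1,e^{-\delta\theta}\}$, equal to $2m$ near $-\infty$, such that $\int_\R\mu q=\mu(+\infty)$. Then $Z:=\mu^{-1}\int_{-\infty}^\theta\mu q$ is positive and solves $Z'+2mZ=q$. It equals $1$ near $-\infty$ and $1+O(e^{-\delta\theta})$ at $+\infty$. The function $\Gamma:=\frac12\int_\theta^{+\infty}(Z-1)$ satisfies~\eqref{eq:Gamma}.

By~\eqref{eq:m1} and~\eqref{eq:m2}, there are $c_1\in(0,1)$ and $R_1>0$ such that $m\geq-1+c_1$ on $\R$ and $m\geq1$ on $(-\infty,-R_1]$. Let $\eta=\min\{d,\delta\}/2$ and let $R_2$ be large. We define $Y$ on three intervals.

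On $(-\infty,-R_1]$, $Y$ is nonincreasing, equals $1$ near $-\infty$, and reaches the value $c_1/4$. There the left-hand side of~\eqref{eq:Y} is at least $d$. On $[-R_1,R_2]$ we take $Y=c_1/4$, and the left-hand side is at least $c_1/2$. On $[R_2,+\infty)$ we take $0\leq Y'\leq\eta(1-Y)$, with equality in the second inequality for $\theta\geq R_2+1$. There the left-hand side is at least
$$\frac d2(1-Y)-|m|\geq\frac d4e^{-\eta(\theta-R_2)}-Ce^{-\delta\theta}\geq\frac d8e^{-\eta(\theta-R_2)},$$
if $R_2$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\Theta$ solve $\Theta'=Y(\Theta)$ with $\Theta(0)=0$. Then $\Theta(\theta)-\theta$ is bounded. Define
$$\Phi_0:=\Theta(\ell_0),\qquad\Phi_i:=\ell_i+\Gamma(\ell_i)\,b_i\quad(1\leq i\leq n),\qquad\Phi_{n+1}:=\ell_{n+1}.$$
Then $|\Phi_i-\ell_i|\leq C_d$ everywhere. Let $\varphi=U_*^{-1}(u)$, and let $\hat\varphi$ be given by Lemma~\ref{lem:corr} with $\sigma=-1$.

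In the rest of the proof, $w$ and all the functions derived from it are built from the datum $a_1u_0$, with $a_1\in(0,1)$. This does not affect the constants above. We will choose $d$, then $K$, then a large $t_1$, and finally $a_1$, so that
\begin{equation}\label{eq:claim2}
\hat\varphi<\min_i\Phi_i\quad\mbox{for }t\geq t_1 .
\end{equation}
Since $\min_i\ell_i\leq\ell+\ln(n+2)$, this gives $\varphi\leq\ell_++C_d$. Together with~\eqref{eq:short}, the proposition follows.

At time $t_1$ we have $\hat\varphi\leq C-\ln h$ and $\Phi_i\geq-\ln a_1-t_1-\ln h-C_d$. So~\eqref{eq:claim2} holds at that time if $a_1$ is small. Suppose that there is a first contact point, at which $\hat\varphi=\Phi_i=\min_l\Phi_l$, and let $\theta=\varphi(t,x)$. At this point $w_i\geq c_dw$, so Lemma~\ref{lem:cells} applies. Also $\theta\geq\ell-C_d\geq-t-C_d$, so property $(c)$ applies. With $b=b[\Phi_i]$, we obtain
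\begin{equation}\label{eq:contact2}
\cN[\Phi_i]+\hat m\,b\leq-K\cE(t,\theta).
\end{equation}
We will show that the left-hand side is at least $-C_d\,\cE$. This is a contradiction for large $K$.

Since $\ell\leq\theta+C_d$, we have
\begin{equation}\label{eq:err}
\big(q(\theta)+t^{-3/4}\one_{\theta\leq2\sqrt t}\big)\,\varepsilon\leq C_d\,\cE .
\end{equation}
By $(a)$, $\theta-\Phi_i=o(1)(1+\theta_-)$, so that $q(\theta)\asymp q(\Phi_i)$. Recall that $|m|+|m'|\leq Cq$ and that $m$ has a limit at $-\infty$. Using also $(b)$, we get
\begin{equation}\label{eq:mhat}
|m(\theta)-m(\Phi_i)|\leq o(1)\,q(\theta),\qquad\hat m-m(\theta)\geq-o(1)\,q(\theta).
\end{equation}

\textit{Case $1\leq i\leq n$.} Here $|\Phi_i-\ell_i|\leq Cd$. We evaluate $q$, $\Gamma$ and its derivatives at $\ell_i$, and write $P=|\nabla\ell_i|^2=1-b_i+O_d(t^{-1})$. Then
$$\nabla\Phi_i=(1+\Gamma'b_i)\nabla\ell_i+\Gamma\nabla b_i,$$
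$$\partial_t\Phi_i-\Delta\Phi_i=(1+\Gamma'b_i)\big(\cN[\ell_i]-P-1\big)-\Gamma''b_iP+\Gamma(\partial_tb_i-\Delta b_i)-2\Gamma'\nabla\ell_i\cdot\nabla b_i .$$
By Lemma~\ref{lem:cells}, it follows that
\begin{align*}
|b-(1-2\Gamma')b_i|&\leq Cd\,|b_i|+C_d\,\varepsilon,\\
|\cN[\Phi_i]+\Gamma''b_i|&\leq q\,(Cd\,|b_i|+C_d\,\varepsilon)+C_d\,t^{-2}.
\end{align*}
In particular $|b|\leq C|b_i|+C_d\varepsilon$, and $b_-\leq C_d\varepsilon$ if $d$ is small. By~\eqref{eq:mhat} and $(b)$,
$$(\hat m-m(\ell_i))\,b\geq-(Cd+o(1))\,q\,|b|-Ct^{-3/4}\one_{\theta\leq2\sqrt t}\,b_- .$$
Combining these estimates with~\eqref{eq:Gamma} and~\eqref{eq:err}, we find
$$\cN[\Phi_i]+\hat m\,b\geq\frac12q\,b_i-(Cd+o(1))\,q\,|b_i|-C_d\,\cE .$$
We fix $d$ so that $Cd\leq\frac14$. Since $|b_i|\leq b_i+C_d\varepsilon$, the right-hand side is at least $-C_d\,\cE$.

\textit{Case $i=0$.} By~\eqref{eq:cell1}, $P=|\nabla\ell_0|^2\leq1-d$ for $t$ large. With $Y$ evaluated at $\Phi_0$, we have $b=1-Y^2P\in[0,1]$ and
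$$\cN[\Phi_0]=(1-Y)(1-YP)-YY'P+O_d(t^{-2}).$$
By~\eqref{eq:Y} and~\eqref{eq:mhat}, $\cN[\Phi_0]+\hat m\,b\geq(c_d-o(1))\,q(\Phi_0)-C_dt^{-2}\geq-C_d\,\cE$.

\textit{Case $i=n+1$.} By~\eqref{eq:moment}, the inequality $w_{n+1}\geq c_dw$ forces $\varepsilon\geq c_d$. So $\theta\geq c_dt$ for $t$ large, and $\hat m=m(\theta)=O(e^{-\delta\theta})$. Moreover $|b|\leq C_d(1+\theta)$ by~\eqref{eq:moment} and~\eqref{eq:cell1}. The left-hand side of~\eqref{eq:contact2} is therefore $O_d(t^{-2})$.

This proves~\eqref{eq:claim2} and the proposition.
\end{proof}

\section{Concluding the proofs of the main results}\label{sec:conclusion}

Any datum~\eqref{eq:ini} is the almost everywhere limit of smooth periodic data $u_0^n$ with values in $(0,1)$ and growing periods. The solutions then converge pointwise, because $|u^n-u|\leq e^{Lt}G_t*|u_0^n-u_0|$, and the same is true of $w$ and $\uK$. So it is enough to prove Theorem~\ref{th:main} in the setting of Section~\ref{sec:general}.

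\subsection{The slow decay case}

Let $u_\alpha$ be the solution with reaction $s-s^{1+\alpha}$ and datum $u_0$. For $\kappa>0$, the function $\kappa u_\alpha$ solves the equation with reaction $s-\kappa^{-\alpha}s^{1+\alpha}$. If $\kappa$ is small, this reaction is below $f$ on $[0,1]$, so $u\geq\kappa u_\alpha$. If $\kappa$ is large, it is above $f_0$ on $[0,1]$ by~\eqref{eq:f0}, so $\overline u\leq\kappa u_\alpha$ for $t\geq t_0$. With Proposition~\ref{prop:model} and~\eqref{eq:short}, we conclude that $u\asymp u_\alpha$.

The reaction $s(1-s)$ is of class $C^{1,\alpha}$ and has slow decay. So the same conclusion holds for it, that is $\uK\asymp u_\alpha$. This proves Theorem~\ref{th:main}~$(i)$.

\subsection{The fast decay case, and consequences}

Theorem~\ref{th:main}~$(ii)$ follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}, since $u\leq1$.

\begin{proof}[Proof of Corollary~\ref{cor:level}]
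Let $\eta,\lambda\in(0,1)$, and suppose that $u(t,x)\geq\eta$ for some $t\geq1$. By parabolic estimates, $u(t,\cdot)\geq\eta/2$ on a ball of radius $c\eta$ around $x$. By the hair-trigger effect~\cite{AW}, $u(t',x)>\lambda$ for all $t'\geq t+X$, where $X$ depends only on $\eta$, $\lambda$, $f$ and $N$. The same is true of $\uK$. Similarly $w(t,x)\geq\eta$ implies $w(t',x)>1$ for $t'\geq t+X$, because $w(t',x)\geq e^{t'-t}(t/t')^{N/2}w(t,x)$.

By Theorem~\ref{th:main}, $u(T(x),x)\geq c$, which gives the second inequality of the corollary. Conversely, if $u(t,x)\geq\lambda$ with $t\geq1$, then $\uK(t,x)$, respectively $w(t,x)$, is at least $c\lambda$. Hence $T(x)<t+X$, up to increasing $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:char}]
If $c^*=2$, then $u\leq Cw$ by Theorem~\ref{th:main}, since $\uK\leq w$. If $c^*>2$, take a nontrivial compactly supported datum and a speed $c\in(2,c^*)$. Along $|x|=ct$ we have $u\to1$ and $w\to0$. This proves $(i)$.

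If $c^*=2$ and $B=0$, the superposition property follows from Theorem~\ref{th:main}~$(ii)$ and the linearity of $w$. Conversely, assume this property, and split $u_0$ into $n$ equal parts. Then $\sum_iu^i\to w$ as $n\to+\infty$, so that $u\asymp\min\{1,w\}$ for all data. By $(i)$, $c^*=2$. If $B$ were positive, we would have $\uK\asymp\min\{1,w\}$. But for $u_0=\one_{x_1\leq0}$ and along $x_1=2t-\ln t$, we have $w\to+\infty$, while $\uK\to0$ by~\cite{Bramson}. Hence $B=0$.
\end{proof}

\appendix
\section{Appendix: bounded subsolutions of the linear equation}

The following estimate quantifies the Dirichlet effect of the constraint $v\leq1$. Without this constraint, the best bound on $v(0,0)$ would be $\nu(\R^N)$.

\begin{prop}\label{prop:app}
Let $\tau\geq1$ and let $\nu$ be a finite positive measure on $\R^N$. Assume that $v\in C^{1,2}([-\tau,0]\times\R^N)$ satisfies
$$0\leq v\leq1,\qquad\partial_tv\leq\Delta v+v,\qquad v(-\tau,x)\leq\int e^{p\cdot x-(1+|p|^2)\tau}\,d\nu(p).$$
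Let $j(p):=(1-|p|^2)_++\tau^{-1/2}$ for $|p|\leq2$, and $j(p):=1$ otherwise. Then
$$v(0,0)\leq C\Big(\int j\,d\nu\Big)^{1/2},$$
where $C$ depends only on $N$.
\end{prop}

\begin{proof}
We may assume that $z:=\int j\,d\nu\in(0,1)$. Let $\pi:=j\nu/z$, which is a probability measure. Let $X_s$ be the diffusion with generator $\Delta$ started from $0$, and consider the martingale
$$Z_s:=z\int e^{p\cdot X_s-|p|^2s}\,d\pi(p).$$
Let $\varsigma$ be the first time at which $Z_s\geq e^s$. The process $e^sv(-s,X_s)$ is a bounded submartingale on $[0,\tau]$, and $\mathbb E[e^\varsigma;\varsigma\leq\tau]\leq z$. By optional stopping and Girsanov's theorem,
\begin{equation}\label{eq:stop}
v(0,0)\leq z+\int\mathbb P^p(\varsigma>\tau)\,d\nu(p).
\end{equation}
Here, under $\mathbb P^p$, $X_s=2ps+\sqrt2\,W_s$ with $W$ a standard Brownian motion.

Let $Q_n(p)$ be the dyadic cube of side $2^{-n}$ containing $p$, and set
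$$\kappa(p):=\sup_{n\geq0}\Big(\ln\frac{2^{-n(N+1)}}{\pi(Q_n(p))}\Big)_+ .$$
At most $C2^{nN}$ such cubes meet the ball $\{|p|\leq2\}$. Hence $\pi(|p|\leq2,\ \kappa>r)\leq Ce^{-r}$ for $r>0$, and $\int_{|p|\leq2}\kappa\,d\pi\leq C$. We claim that
\begin{equation}\label{eq:ballot}
\mathbb P^p(\varsigma>\tau)\leq C\Big(1+\ln\frac1z+\kappa(p)\Big)j(p)\quad\mbox{for }\frac12\leq|p|\leq2 .
\end{equation}
For all other $p$ we have $j(p)\geq\frac34$. So~\eqref{eq:stop} and~\eqref{eq:ballot} give $v(0,0)\leq Cz(1+\ln\frac1z)\leq C\sqrt z$, as wanted.

To prove~\eqref{eq:ballot}, let $\beta=(1-|p|^2)_+$. Given $s$, choose $n$ such that $2^{n-1}<1+s+|W_s|\leq2^n$. For $p'\in Q_n(p)$,
$$p'\cdot X_s-|p'|^2s-s=\sqrt2\,p'\cdot W_s-(1-|p|^2)s-|p'-p|^2s\geq\sqrt2\,p\cdot W_s-\beta s-C .$$
We keep only the contribution of $Q_n(p)$ in $Z_s$. On the event $\{\varsigma>\tau\}$, we get for all $s\leq\tau$ that
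$$\sqrt2\,p\cdot W_s\leq\beta s+\ln\frac1z+\kappa(p)+(N+1)\ln(1+s+|W_s|)+C .$$
Let $W^1=W\cdot p/|p|$, and let $W^\perp$ be the orthogonal component. Then $W^1_s<a+C\beta s+s^{1/4}$ on $[0,\tau]$, where
$$a:=C\Big(1+\ln\frac1z+\kappa(p)\Big)+\sup_{s\geq0}\big(C\ln(1+s+|W_s^\perp|)-s^{1/4}\big)\geq1 .$$
The supremum is integrable and independent of $W^1$. So we may condition on $W^\perp$ and treat $a$ as a constant.

What remains is a classical moving boundary estimate~\cite{Uchiyama}. We include a short argument in the spirit of~\cite{DSW}. Let $V_s:=a+C\beta s+s^{1/4}-W_s^1$, and let $\varpi(s)$ be the probability that $V>0$ on $[0,s]$. By optional stopping,
$$F(s):=\mathbb E\big[V_s;\ V>0\mbox{ on }[0,s]\big]=a+\int_0^s\Big(C\beta+\frac14r^{-3/4}\Big)\varpi(r)\,dr .$$
Both $(V_s)_+$ and the indicator of this event are nonincreasing functions of the increments of $W^1$. By Harris's inequality they are positively correlated, so $F(s)\geq c\sqrt s\,\varpi(s)$. Therefore $F'\leq C(\beta+s^{-3/4})s^{-1/2}F$. Since $F(1)\leq Ca$, we get
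$$\varpi(s)\leq C\,a\,s^{-1/2}e^{C\beta\sqrt s}\quad\mbox{for }s\geq1 .$$
Taking $s=\min\{\tau,\beta^{-2}\}$ gives $\varpi(\tau)\leq Ca\,j(p)$. Averaging over $W^\perp$, we obtain~\eqref{eq:ballot}.
\end{proof}

\end{document}
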